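\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fB}{\mathfrak{B}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\begin{document}
\title{Spaces of Topologically Trivial Legendrian Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper is about families of Legendrian unknots in tight contact 3-manifolds. Y.~Eliashberg and M.~Fraser \cite{EF} proved that $tb$ and $r$ determine such a knot up to Legendrian isotopy, and so listed the components of the space of Legendrian unknots. Here we find the topology of every component. The answer depends on the number
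$$k=\tfrac12\,(-tb-|r|-1)$$
of pairs of opposite stabilizations, and it involves the space $\Rat_k$ of based rational maps $\C P^1\to\C P^1$ of degree $k$. Sections~\ref{sec:prelim}--\ref{sec:main} prove that, once a base point is fixed, the inclusion of the Legendrian unknots with given $(tb,r)$ into the smooth unknots has homotopy fiber $\Rat_k$ (Theorem~\ref{thm:main}). Section~\ref{sec:sphere} treats the standard $S^3$, where the space of parametrized Legendrian unknots with given $(tb,r)$ turns out to be weakly homotopy equivalent to
$$U(2)\times\Rat_k .$$
As an application we obtain 2-spheres of Legendrian unknots which are contractible as formal Legendrian embeddings, but not as genuine ones. This answers Question~1.1 of E.~Fern\'andez and H.~Min \cite{FM}.

The closest earlier result is due to E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas \cite{FMP}. They treated the case $k=0$ and showed that the inclusion is then a weak homotopy equivalence. Fern\'andez and Min \cite{FM} obtained results of the same kind for many other knots and links with maximal $tb$. They also note, crediting Fern\'andez, that such statements fail in the presence of stabilizations of both signs. In the other direction, the parametric Fuchs--Tabachnikov theorem (see \cite{Mu,CP}) realizes any given formal family after sufficiently many stabilizations, and fundamental groups of spaces of unknots in overtwisted manifolds were computed in \cite{FFPS}. We know of no previous computation of the homotopy type of a component with $k>0$ in a tight manifold.

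As in \cite{EF}, we simplify the characteristic foliation of a spanning disk along trees of separatrices. The new point is that the choices involved form a contractible space. What survives the simplification is a configuration of positive and negative saddles, in which only saddles of the same sign may collide. These are the zeros and the poles of a rational function. We rely on the theorem of Eliashberg and N.~Mishachev \cite{EM}, and our notion of a caught zero is modelled on their allowable singular points. The use of microfibrations follows \cite{FMP}, and isolating blocks come from Conley's theory.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Ge} for basic contact topology. Contact structures are positive and cooriented. Surfaces are compact and oriented, and may have corners. Function spaces carry the $C^\infty$-topology. \emph{Equivalence} means weak homotopy equivalence, and \emph{contractible} means weakly contractible.

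\subsection{Tight forms on surfaces}

A 1-form $\beta$ on a surface $\Sigma$ with area form $\omega$ defines a vector field $X$ by $i_X\omega=\beta$. By orbits and zeros of $\beta$ we mean those of $X$. We call $\beta$ \emph{tight} if some embedding $\Sigma\to S^3$ pulls the standard contact form back to a positive multiple of $\beta$. By Gray's theorem this is an open condition.

At a zero of a tight form we have $d\beta\ne0$, and the zero is \emph{positive} or \emph{negative} according to the sign of $d\beta$. We write $d_\pm(V)$ for the total index of the positive, respectively negative, zeros in a set $V$. A tight sphere has $d_+=d_-=1$. Reversing the orientation of $\Sigma$ reverses the flow and exchanges the signs. The notions and statements obtained in this way will be called \emph{dual}.

A source or sink is \emph{radial} if in some coordinates $\beta$ is a positive multiple of $x\,dy-y\,dx$. At a boundary point we require $\Sigma$ to be a half-plane in these coordinates. A disk is \emph{repelling} if $X$ points transversally outward along its boundary. A \emph{source disk} is a repelling disk with $d_+=1$, or equivalently with $d_-=0$. \emph{Attracting disks} and \emph{sink disks} are defined dually.

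We will use the following known results.

\begin{Thm}\label{thm:known}
\begin{enumerate}
\item[(a)] {\rm(Giroux \cite{Gi}; see also \cite{Ge})} Let $\alpha_\lambda$ be a compact family of contact forms near a surface $\Sigma$, all having the same restriction to $\Sigma$ as $\alpha_0$. Then there is a family of isotopies $\psi_{\lambda,s}$, fixed on $\Sigma$, such that $\psi_{\lambda,1}^*\alpha_\lambda$ is a positive multiple of $\alpha_0$ near $\Sigma$.
\item[(b)] {\rm(Eliashberg \cite{E1})} Every tight contact structure on $\R^3$ is isomorphic to the standard one.
\item[(c)] {\rm(Eliashberg--Mishachev \cite{EM})} The space of tight contact structures on $\R^3$ which are standard at infinity is contractible.
\item[(d)] {\rm(Giroux \cite{Gi}; see also \cite[\S2.4]{EM})} If a tight form on a sphere has nondegenerate zeros and no saddle connections, then its positive zeros and the stable separatrices of its positive saddles form a connected graph. A form on a sphere is tight if it has a repelling disk $E$ such that some positive multiple of the form has positive differential on $E$, and some positive multiple has negative differential on the closure of the complement.
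\item[(e)] {\rm(Eliashberg \cite{E2}; see also \cite[\S2.3]{EM})} A source disk in a tight contact manifold can be changed by a $C^0$-small isotopy, fixed near the boundary, into a disk whose only zero is a radial source.
\end{enumerate}
\end{Thm}

Part (a) holds for surfaces with boundary too. One first adjusts the normal derivative of the isotopy so that the forms agree at all points of $\Sigma$, and then the Moser vector field vanishes on $\Sigma$. By (b), a disk in any tight manifold inherits a tight form in our sense.

\subsection{Singularities}\label{sec:sing}

A tight form has \emph{finite type} if all its zeros have finite multiplicity. This is an open condition, and its complement has infinite codimension. By Thom's transversality theorem, for any open set $O$ of tight forms the subset $O^\circ$ of forms of finite type is equivalent to $O$.

The linear part of $X$ at a zero has nonzero trace. So a zero of finite multiplicity is topologically a source, a sink, a saddle or a saddle-node \cite[Chapter 2]{DLA}. At most two orbits end at a positive zero, and at most two start at a negative one.

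A negative zero $y$ which is not a sink has a one-dimensional strong stable manifold. We call its two halves the \emph{principal orbits} of $y$. Each side of this curve is of one of two kinds. On a \emph{parabolic} side all nearby orbits tend to $y$. On a \emph{hyperbolic} side exactly one orbit leaves $y$, and it separates two hyperbolic sectors. At least one side is hyperbolic.

\subsection{Two lemmas from homotopy theory}

A map is a \emph{microfibration} if homotopies of disks, with a given initial lift, can be lifted for a short time. An example is the restriction to an open set of a continuous linear map which has a continuous linear section. This covers all the restriction maps of differential forms used below.

\begin{Lem}[{\cite[Lemma 2.2]{We}}]\label{lem:weiss}
A microfibration with contractible fibers is an equivalence.
\end{Lem}

\begin{Lem}[{\cite[Theorem A.3.1]{Lu}}]\label{lem:cover}
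Let $U_a$ be open subsets of a space $T$, indexed by a partially ordered set $\fB$. For a finite nonempty chain $\sigma\subset\fB$ put $U_\sigma=\bigcap_{a\in\sigma}U_a$. Suppose that for every $x\in T$ the partially ordered set $\{a: x\in U_a\}$ is contractible. Then $\hocolim_\sigma U_\sigma\to T$ is an equivalence.
\end{Lem}

\subsection{Spaces of unknots and Main Theorem}

Let $(M,\xi)$ be a connected tight contact 3-manifold without boundary. Fix $x_0\in M$ and a nonzero vector $v\in\xi_{x_0}$. Let $\cK$ be the space of embeddings $\gamma:S^1\to M$ which bound embedded disks and satisfy $\gamma(0)=x_0$ and $\gamma'(0)\in\R_{>0}v$. Let $\cL_{t,r}\subset\cK$ consist of the Legendrian embeddings with Thurston--Bennequin invariant $t$ and rotation number $r$. It is nonempty exactly when
$$k=\tfrac12(-t-|r|-1)$$
is a nonnegative integer \cite{EF}.

Let $\Rat_k$ be the space of rational functions $g/f$, where $f$ and $g$ are coprime complex polynomials, $f$ is monic of degree $k$, and $\deg g<k$. Thus $\Rat_0$ is a point and $\Rat_1\cong\C\times\C^*$.

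\begin{Thm}\label{thm:main}
For every tight $(M,\xi)$ and every $(t,r)$ as above, the homotopy fiber of the inclusion $\cL_{t,r}\to\cK$ is weakly homotopy equivalent to $\Rat_k$.
\end{Thm}

The proof is completed in Section~\ref{sec:end}. Since $\cK$ and $\Rat_k$ are connected, the theorem contains the classification of \cite{EF}. The case $k=0$ is the Legendrian part of \cite[Theorem 1.5.3]{FMP}.

\section{Manipulation of characteristic foliation}\label{sec:manip}

In this section we enclose the zeros of a tight form in boxes, each of which is essentially of one sign. We show that the contents of such a box form a contractible space (Proposition~\ref{prop:red}), that systems of such boxes exist (Proposition~\ref{prop:standard}), and that one standard system can be compared with all the others (Proposition~\ref{prop:meet}).

\subsection{Connected sums}

\begin{Lem}\label{lem:sum}
Let $\Sigma_1,\Sigma_2$ carry tight forms. Let $x_1\in\Sigma_1$ be a radial sink and $x_2\in\Sigma_2$ a radial source, both in the interior or both on the boundary. Remove small round neighborhoods of $x_1$ and $x_2$, and glue the resulting circles, or half-circles, by any diffeomorphism compatible with the orientations. Then the resulting foliation is tight.
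\end{Lem}

\begin{proof}
By Theorem~\ref{thm:known}(a) we can enlarge the surfaces so that $x_1,x_2$ are interior points. Write $S^3=\R^3\cup\infty$, with the form $dz+x\,dy-y\,dx$ on $\R^3$. The closure $S_0$ of the plane $z=0$ is a great sphere, with a radial source at $0$ and a radial sink at $\infty$. It is preserved by the contact dilations $\delta_s(x,y,z)=(sx,sy,s^2z)$.

By Theorem~\ref{thm:known}(a) and the contact disk theorem, we can embed $\Sigma_2$ so that it coincides with $S_0$ in a ball around $x_2=0$. After a dilation it coincides with $S_0$ outside a small ball $B_\infty$ around $\infty$. Likewise we can make $\Sigma_1$ coincide with $S_0$ outside a small ball $B_0$ around $0$. Then $\Sigma_1\cap B_0$, $\Sigma_2\cap B_\infty$ and the annulus of $S_0$ between them realize the sum for one gluing map.

Any other gluing map differs from this one by a product of circle diffeomorphisms $C^\infty$-close to the identity. By Gray's theorem each factor is the holonomy of a small perturbation of $S_0$ inside a spherical shell. Further dilation makes room for as many disjoint shells as we need.
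\end{proof}

A \emph{connection} is an orbit which runs from a zero to a zero. A form is \emph{acyclic} if it has finitely many zeros, no closed orbits and no oriented cycles of connections.

\begin{Lem}\label{lem:insert}
\begin{enumerate}
\item[(a)] Let $\beta$ be an acyclic form on a sphere with a repelling disk $E$. If $d\beta>0$ at the zeros in $E$ and $d\beta<0$ at all other zeros, then $\beta$ is tight.
\item[(b)] A tight surface remains tight when a neighborhood of an interior radial source is replaced by a tight source disk.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) An acyclic flow has a Lyapunov function $\varphi$, with $d\varphi(X)>0$ off the zeros \cite{Co}. For large $c$ we have $d(e^{c\varphi}\beta)>0$ on $E$ and $d(e^{-c\varphi}\beta)<0$ outside $\Int E$. Apply Theorem~\ref{thm:known}(d).

(b) Embed the source disk in $S^3$ and extend it to an embedded sphere. The complementary disk is a sink disk. By the dual of Theorem~\ref{thm:known}(e) we may assume that its only zero is a radial sink. It has no closed orbits, so all its orbits tend to this sink. Apply Lemma~\ref{lem:sum}.
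\end{proof}

\subsection{Boxes}

A \emph{polygon} is a disk with $2m$ convex corners, $m\ge1$, whose sides are labelled alternately as \emph{entrances} and \emph{exits}. Its \emph{weight} is $m-1$. It is a \emph{box} for $\beta$ if $X$ is transverse to each closed side, pointing inward along the entrances and outward along the exits. The total index of $X$ in a box is minus the weight. A \emph{system} in a box $W$ is a finite family of disjoint boxes in $\Int W$ whose interiors contain all the zeros of $W$.

A \emph{completion} of a box $W$ is a foliated disk $\widehat W$, containing $W$ in its interior, with the following properties. The zeros outside $W$ are radial and lie on $\p\widehat W$, one source for each entrance and one sink for each exit. Every other orbit of the annulus $\widehat W\setminus W$ either joins a side of $W$ to the corresponding zero, or joins one of these sources to an adjacent sink. The curve $\p\widehat W$ consists of zeros and of orbits of the second kind.

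A model for the annulus is
\begin{equation}\label{eq:collar}
\begin{gathered}
C_m=\{(\theta,\rho):\ \theta\in\R/2\pi\Z,\ 0\le\rho\le1+|\cos m\theta|\},\\
\beta_m=\sin m\theta\,d\rho-m\rho\cos m\theta\,d\theta .
\end{gathered}
\end{equation}
Its zeros are the $2m$ points $\rho=\sin m\theta=0$, which are radial in the coordinates $(\sin m\theta,\rho)$. Its orbits are the rays $\sin m\theta=0$ and the arcs $\rho=c\,|\sin m\theta|$. Any two boxes with $2m$ sides have isomorphic germs of foliation along the boundary, so $C_m$ can be attached to each of them.

\begin{Lem}\label{lem:completion}
If one completion of a box is tight, then so is every other.
\end{Lem}

\begin{proof}
Remove small half-disks around the $2m$ boundary zeros. What remains of the two annuli is a union of flow boxes, so the identity of $W$ extends to an isomorphism of the two truncated completions. Thus one completion is obtained from the other by regluing the half-disks. Each regluing is a connected sum with half of the sphere $S_0$, and Lemma~\ref{lem:sum} applies.
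\end{proof}

We call a box \emph{taut} if its completions are tight. This is an open condition on $\beta$.

\begin{Lem}[Gluing]\label{lem:glue}
Let $W_1,\dots,W_s$ be a system in a box $W$. If all the $W_i$ are taut, then $W$ is taut. For $s=1$ the converse also holds.
\end{Lem}

\begin{proof}
Suppose that a simple closed curve is made of orbit segments outside the $W_i$ and of arcs which cross distinct boxes $W_i$ from an entrance to an exit. Change $X$ inside the crossed boxes so that these arcs become orbits. The curve then encloses total index $1$. But every $W_i$ has index $\le0$. An arc cuts $W_i$ into two pieces, and a piece containing $2j+1$ corners of $W_i$ has index $-j\le0$. So there is no such curve.

By the Poincar\'e--Bendixson theorem, every orbit outside the $W_i$ therefore reaches $\p W$ or some $W_i$ in both directions. Moreover, we can number the boxes so that no such orbit runs from $W_j$ to $W_i$ with $j\ge i$.

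If $s=0$, then $W$ has weight $0$ and half of $S_0$ is a completion. If $s=1$, then $W$ and $W_1$ have the same weight. The flow carries the sides of $W_1$ into the sides of $W$, preserving the labels and the cyclic order, and hence bijectively. So a completion of $W$ is also a completion of $W_1$. This proves both statements for $s=1$.

Let $s\ge2$. Consider the union of the entrances of $W$, the box $W_1$, and all orbit segments arriving at $W_1$. It is backward invariant in $W$ and misses the other $W_i$. Thicken it slightly to a region whose frontier in $W$ is transverse to $X$ and has its endpoints at the corners of $W$. The frontier has no closed component, since such a component would enclose index $1$. So it consists of arcs, which cut $W$ into boxes. Each of these contains fewer than $s$ of the $W_i$, and is taut by induction.

We recover $W$ from these pieces by repeatedly gluing a whole exit of one box to a whole entrance of another. Take the connected sum of their completions at the corresponding sink and source, with a gluing map which matches the two sides. The result is a completion of the union, and it is tight by Lemma~\ref{lem:sum}.
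\end{proof}

\subsection{Boxes of one sign}

Fix integers $p,q\ge0$ and a polygon $P$ of weight $p+q$. Let $\cF_{p,q}$ be the space of forms on $P$ for which $P$ is a taut box with
$$d_+(P)=-p,\qquad d_-(P)=-q .$$
Let $\eta$ be the infinite jet along $\p P$ of some form for which $P$ is a box. We denote by $\cF^\eta_{p,q}\subset\cF_{p,q}$ the subspace of forms with this jet.

\begin{Lem}\label{lem:jet}
The inclusion $\cF^\eta_{p,q}\to\cF_{p,q}$ is an equivalence.
\end{Lem}

\begin{proof}
Let $\beta_0$ have jet $\eta$, and let $\beta_\lambda$ be a compact family in $\cF_{p,q}$. Choose a slightly smaller polygon $P'$ which is a box for all $\beta_\lambda$, and such that no convex combination of $\beta_\lambda$ and $\beta_0$ vanishes outside $\Int P'$. Let $\chi$ be a cutoff function equal to $0$ on $P'$ and to $1$ near $\p P$. By the case $s=1$ of Lemma~\ref{lem:glue}, the forms $(1-\tau\chi)\beta_\lambda+\tau\chi\beta_0$, $0\le\tau\le1$, lie in $\cF_{p,q}$. This homotopy moves the family into $\cF^\eta_{p,q}$ and preserves that subspace.
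\end{proof}

We close up a box $W$ with $2m$ sides to a sphere $S(W)$ as follows. Attach $C_m$, then its mirror image in $\{\rho\le0\}$, and then an acyclic box whose zeros are $m-1$ negative saddles. Every neighborhood of $\widehat W=W\cup C_m$ contains a repelling disk $E$ whose zeros are those of $W$ together with the $m$ sources of $C_m$. All zeros outside $E$ are negative.

\begin{Lem}\label{lem:sphere}
\begin{enumerate}
\item[(a)] An acyclic box all of whose zeros are positive is taut.
\item[(b)] $S(W)$ is tight if and only if $W$ is taut and $d_-(W)=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) follows by applying Lemma~\ref{lem:insert}(a) to $S(W)$.

If $S(W)$ is tight, then $W$ is taut, and $d_-(S(W))=1$ gives $d_-(W)=0$. Conversely, suppose that $W$ is taut and $d_-(W)=0$. A neighborhood of $\widehat W$ in $S(W)$ is tight by Theorem~\ref{thm:known}(a), so we can take $E$ to be a tight source disk. Replacing $E$ by a radial source gives a tight sphere, by Lemma~\ref{lem:insert}(a). Now put $E$ back using Lemma~\ref{lem:insert}(b).
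\end{proof}

The next statement is equivalent to the case $k=0$ of Theorem~\ref{thm:main}, which is due to \cite{FMP}. We include a short proof.

\begin{Prop}\label{prop:red}
The spaces $\cF^\eta_{p,0}$ and $\cF^\eta_{0,q}$ are contractible.
\end{Prop}

\begin{proof}
Let $\Sigma\subset S^3$ be a disk or a sphere with a tight form $\beta$. Let $\cT(\Sigma,\beta)$ be the space of tight contact forms on $S^3$ which restrict to $\beta$. It is nonempty, because all embeddings of $\Sigma$ in $S^3$ are related by orientation preserving diffeomorphisms. We claim that it is contractible.

By Theorem~\ref{thm:known}(a), a compact family in $\cT(\Sigma,\beta)$ can be deformed so that all its members agree with one of them near $\Sigma$. With this form, each component of $S^3\setminus\Sigma$ is the standard $\R^3$ by Theorem~\ref{thm:known}(b). Theorem~\ref{thm:known}(c) now contracts the family of contact structures, and the choice of defining forms is convex. The structures on $S^3$ remain tight by Gray's theorem. This proves the claim.

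Embed the sphere $S=S(P)$ in $S^3$, and let $\beta_0$ be the fixed form on the disk $\Delta=S\setminus\Int P$. By Lemma~\ref{lem:sphere}(b), restriction to $P$ gives a surjection $\cT(\Delta,\beta_0)\to\cF^\eta_{p,0}$. The target is nonempty by Lemmas~\ref{lem:sphere}(a) and \ref{lem:jet}, so $\beta_0$ is tight. This map is a microfibration, and its fiber over $\beta$ is $\cT(S,\beta\cup\beta_0)$. Apply Lemma~\ref{lem:weiss}. The second space is dual to the first.
\end{proof}

\subsection{Counting singularities}

For the rest of Section~\ref{sec:manip} all forms have finite type.

\begin{Lem}\label{lem:acyclic}
A tight form on a disk or a sphere is acyclic.
\end{Lem}

\begin{proof}
A closed orbit would bound an overtwisted disk. Suppose that there is a cycle of connections through distinct zeros. Near each of these zeros we want an orbit which passes from arbitrarily near the incoming connection to arbitrarily near the outgoing one. If the two connections bound a hyperbolic sector, such an orbit exists. Otherwise the zero is a saddle-node, and we remove it by an arbitrarily small perturbation. The orbits near its central separatrix then sweep out the whole former parabolic sector, and one of them has the required property.

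Small shifts of the flow along the connections now produce a closed orbit. This is impossible, because tightness is an open condition.
\end{proof}

Thus a half-orbit which stays in a taut box $W$ converges to a zero, and a limit of connections is a chain of connections. Chains of connections contained in $W$ define a partial order on the zeros of $W$. A set of zeros is an \emph{upper set} in $W$ if it contains the end of every connection in $W$ which starts in it.

\begin{Lem}\label{lem:count}
If $W$ is taut, then $d_+(J)\le0$ for every upper set $J$ in $W$. Together with the dual statement, this gives $d_\pm(W)\le0$. It also gives $d_-\le0$ and $d_+\ge1$ for every repelling disk in $W$, and the dual inequalities for attracting disks.
\end{Lem}

\begin{proof}
Embed $\widehat W$ in $S^3$ and extend it to a sphere. Perturb the sphere slightly so that its zeros are nondegenerate and there are no saddle connections. The zeros of $W$ which lie near $J$ still form an upper set $J'$, and $d_+(J')=d_+(J)$.

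By Theorem~\ref{thm:known}(d), each source in $W$ is joined by a path of positive separatrices to one of the sources on $\p\widehat W$. Assign to it the first saddle on a shortest such path. This assignment is injective. The saddle lies in $W$ and receives a connection in $W$ from the source, so it lies in $J'$ whenever the source does. Hence $d_+(J')\le0$.
\end{proof}

Let $N\subset W$ be a repelling disk and $x\notin N$ a zero of $W$. We say that $N$ \emph{catches} $x$ in $W$ in either of two cases:
\begin{itemize}
\item $x$ is positive, and some connection in $W$ runs from $N$ to $x$;
\item $x$ is negative and not a sink, and both its principal orbits are connections in $W$ starting in $N$.
\end{itemize}

\begin{Lem}\label{lem:catch}
Let $W$ be taut, $N\subset W$ a repelling disk, and $J$ an upper set in $W$ which is disjoint from $N$ and has $d_+(J)\ge0$. Then $N$ catches in $W$ a zero outside $J$.
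\end{Lem}

\begin{proof}
Suppose not. All orbits in this proof are taken in $W$. Call a connection from $y$ to $z$ \emph{bad} if $y$ is negative and outside $N\cup J$, $z$ is outside $J$, and either $z$ is positive or the connection is a principal orbit of $z$. There are finitely many bad connections, and we use induction on their number.

If there are none, then no chain leads from $N$ to a positive zero outside $N\cup J$. Indeed, such a chain avoids $J$, and its first positive zero outside $N$ would either be caught or be the end of a bad connection. So the smallest upper set containing $J$ and the zeros of $N$ has $d_+=d_+(N)+d_+(J)\ge1$. This contradicts Lemma~\ref{lem:count}.

Otherwise choose a bad connection $\gamma$ from $y$ to $z$ with $y$ minimal. Since $y$ is not caught, one of its principal orbits, say $\gamma'$, does not come from $N$. We claim that orbits passing sufficiently near a given point of $\gamma'$ do not come from $N$ either. If they did, in the limit we would get a chain
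$$x_0\to x_1\to\dots\to x_l\to y,\qquad l\ge1,$$
ending with $\gamma'$, where $x_0\in N$ and $x_1,\dots,x_l\notin N\cup J$. By the minimality of $y$ this chain contains no bad connection. So $x_l$ is positive, and then so are $x_{l-1},\dots,x_1$. But then $x_1$ is caught. This proves the claim.

Take a small flow box around a point of $\gamma$. We can choose it to meet no orbit coming from $J$, and none of the finitely many other orbits which end at a positive zero, start at a negative zero, or are principal. Shift the flow slightly in this box, so that the orbit arriving at $z$, followed backward, passes $y$ through the hyperbolic sector between $\gamma$ and $\gamma'$. By the claim, this orbit does not come from $N$. The connection $\gamma$ has disappeared, and the orbits just listed are unchanged. So $W$ is still taut, $J$ is still an upper set, and $N$ still catches nothing outside $J$, while there is one bad connection fewer.
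\end{proof}

\subsection{The standard system of boxes}

Let $P$ be a taut box. For a compact set $B\subset P$, let $\Inv B$ be the union of all complete orbits contained in $B$. For a system $\cW$ we write $\Inv\cW$ for the invariant set of the union of its boxes.

A \emph{block} is a compact subsurface whose boundary is transverse to $X$, apart from convex corners at which an entrance meets an exit. An isolated invariant set equals $\Inv B$ for arbitrarily small blocks $B$ \cite{CE,WY}. A block which is a disk is a box, a repelling disk or an attracting disk.

Let $W\subset P$ be such a disk. We call $W$ \emph{unobstructed} if it satisfies the following condition and its dual:
\begin{quote}
For every repelling disk $N\subset W$, and every family of disjoint sink disks in $W\setminus N$, the disk $N$ catches in $W$ a zero outside these sink disks.
\end{quote}
Taking $N=W$, we see that an unobstructed disk is a box. By Lemma~\ref{lem:catch} taut boxes are unobstructed. We now prove the converse, and construct the standard system on the way.

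Let $W$ be unobstructed. Consider finite families $\cE$ of disjoint source disks and sink disks in $\Int W$ which contain all the sources and sinks of $W$. The \emph{vertices} of $\cE$ are its disks and the zeros of $W$ outside them. Fix $\cE$ with the least number of vertices. It has the following property:
\begin{quote}
$(*)$ A source or sink disk in $\Int W$, which contains or misses each disk of $\cE$, contains only one vertex.
\end{quote}
We are free to shrink the disks of $\cE$ along the flow.

Call source disks and positive zeros \emph{positive vertices}. Let $A_+$ be the union of the sets $\Inv E$ for the source disks $E\in\cE$, the remaining positive vertices, and the connections in $W$ from one positive vertex to another. There are finitely many such connections, since each of them ends at a positive zero. So $A_+$ is compact. It is an isolated invariant set, because an orbit which stays near $A_+$ starts and ends at positive vertices. Define $A_-$ dually, and put $A=A_+\sqcup A_-$.

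\begin{Prop}\label{prop:standard}
\begin{enumerate}
\item[(a)] A source disk of $\cE$ catches no negative zero which is a vertex. The dual statement also holds.
\item[(b)] There is a system $\cW^*$ of taut boxes in $W$ with $\Inv\cW^*=A$, each box of which has $d_-=0$ or $d_+=0$.
\item[(c)] $W$ is taut.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) Suppose that a source disk $E\in\cE$ catches a negative zero $y$ which is a vertex. The principal orbits of $y$ and an arc of $\p E$ bound an open disk $\Omega$ disjoint from $E$. These orbits meet no other disk of $\cE$.

We claim that $d_+(\Omega)=0$. A small perturbation near $y$ makes $y$ a nondegenerate saddle and creates only negative zeros. After it, the zeros in $\Omega$ form an upper set in $P$, so $d_+(\Omega)\le0$ by Lemma~\ref{lem:count}. Also $E\cup\overline\Omega$ can be slightly enlarged to a repelling disk, so $1+d_+(\Omega)\ge1$. This proves the claim.

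Return to the original form. If the side of $y$ facing away from $\Omega$ is hyperbolic, then $E\cup\overline\Omega$ again enlarges to a repelling disk. This is a source disk containing the vertices $E$ and $y$. Otherwise the side facing $\Omega$ is hyperbolic, and the only orbit leaving $y$ ends at a zero in $\Omega$. Then $y$ and the zeros in $\Omega$ are exactly the zeros of an attracting disk disjoint from $E$. This is a sink disk containing at least two vertices. Both cases contradict $(*)$.

(b) Take a small block $B$ with $\Inv B=A$, having one component for each component of $A$. We may assume that it contains the disks of $\cE$. The components around $A_+$ have $d_-=0$, and those around $A_-$ have $d_+=0$.

Suppose that a component around $A_+$ is a disk without corners. It has index $1$, so $d_+=1$, and by Lemma~\ref{lem:count} it is a source disk. By $(*)$ it contains a single vertex $E\in\cE$, which is therefore joined to no other positive vertex. By (a), every zero caught by $E$ lies in a sink disk of $\cE$. This is impossible, since $W$ is unobstructed. Together with the dual argument, this shows that every component of $B$ which is a disk is a box.

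Suppose that some component of $B$ is not a disk, and take an innermost hole. If its boundary has $2j$ corners, the total index in the hole is $1+j>0$. But the zeros in the hole lie in boxes, which have index $\le0$. So there are no holes, and the components of $B$ form a system $\cW^*$.

Let $K$ be a box of $\cW^*$ around $A_+$. Replace its source disks from $\cE$ by radial sources. The resulting box is taut by Lemma~\ref{lem:sphere}(a). Putting the source disks back, we see from Lemma~\ref{lem:insert}(b) that $K$ is taut. The boxes around $A_-$ are treated dually.

(c) This follows from (b) and Lemma~\ref{lem:glue}.
\end{proof}

Apply the construction to $W=P$, and fix the resulting $\cE$, $A$ and $\cW^*$. We call $\cW^*$ the \emph{standard system}. It is not unique. The following proposition, which is the main step of the paper, shows that it has a common refinement with any other system.

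\begin{Prop}\label{prop:meet}
Let $\cW$ be any system of taut boxes in $P$, and put $I=A\cap\Inv\cW$. Then every neighborhood of $I$ contains a system $\cW'$ of taut boxes with $\Inv\cW'=I$.
\end{Prop}

\begin{proof}
The set $I$ is isolated and contains all the zeros. A region enclosed by $I$ is invariant and lies in a box of $\cW$ and in a box of $\cW^*$, so it is part of $I$. Hence $I$ has arbitrarily small neighborhoods which are disjoint unions of open disks. Take a block for $I$ in such a neighborhood and fill in its holes. Let $W'$ be a component of the result, and let $W\in\cW$ be the box containing it. By Proposition~\ref{prop:standard}(c) it suffices to prove that $W'$ is unobstructed. By duality we need only check the first half of the definition.

So suppose that $N\subset W'$ is a repelling disk which catches in $W'$ only zeros of $J'$, where $J'$ is the set of zeros in some disjoint sink disks in $W'\setminus N$. Then $J'$ is an upper set in $W$, and $d_+(J')=0$. We will contradict Lemma~\ref{lem:catch} for the taut box $W$. We use the following observation: a connection which starts in $N$ and lies in both $W$ and $A$ belongs to $I$, and so lies in $W'$.

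The set $\Inv N$ is connected and contained in $A$. There are two cases.

\smallskip
\emph{Case 1: $\Inv N\subset A_-$.} The sources in $A_-$ lie in sink disks of $\cE$, and each zero of $N$ is reached by a chain from a source in $N$. So every zero of $N$ lies in a sink disk of $\cE$. A connection starting at such a zero stays in that disk, and hence lies in $A_-$. By the observation, every zero caught by $N$ in $W$ is caught in $W'$, and so belongs to $J'$. This contradicts Lemma~\ref{lem:catch}.

\smallskip
\emph{Case 2: $\Inv N\subset A_+$.} Add to $\Inv N$ the sets $\Inv E$, for those source disks $E\in\cE$ which contain a zero of $N$. The union is a connected subset of $A_+$ with no orbit entering it. Take a small repelling neighborhood of it and fill in the holes. We get a repelling disk inside a box of $\cW^*$, containing only positive vertices. It is a source disk, so by $(*)$ it contains only one vertex. Thus all zeros of $N$ lie in a single source disk $E\in\cE$.

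Let $J''$ be the set of zeros of $W$ which lie in sink disks of $\cE$. It is an upper set in $W$, disjoint from $N$. Define the analogous set in every box of $\cW$. Each of these sets has $d_+\le0$ by Lemma~\ref{lem:count}, and their union has $d_+=0$. Hence $d_+(J'')=0$. The upper set $J=J'\cup J''$ therefore satisfies
$$d_+(J)=d_+(J')+d_+(J'')-d_+(J'\cap J'')\ge0,$$
again by Lemma~\ref{lem:count}.

By Lemma~\ref{lem:catch}, $N$ catches in $W$ some zero $x\notin J$. If $x\in E$, the connections from $N$ to $x$ lie in $\Inv E\subset A_+$. If $x\notin E$, then $x$ is a vertex, since $x\notin J''$ and no orbit enters a source disk. It is caught by $E$ in $P$, so it is positive by Proposition~\ref{prop:standard}(a), and again the connections from $N$ to $x$ lie in $A_+$. By the observation, $N$ catches $x$ in $W'$. Thus $x\in J'$, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

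\subsection{General scheme of proof}

Put $n=-t$, and define $p,q$ by $p+q=n-1$ and $q-p=r$. Then $k=\min(p,q)$. The argument has three steps.
\begin{enumerate}
\item We identify the homotopy fiber of $\cL_{t,r}\to\cK$ with $\cF_{p,q}$ (Proposition~\ref{prop:disks}).
\item We cover $\cF_{p,q}$ by open sets indexed by systems of boxes, and forget what is inside the boxes (Proposition~\ref{prop:forms}).
\item We do the same for a space of vector fields built from pairs of coprime polynomials, and arrive at the same result (Proposition~\ref{prop:poly}).
\end{enumerate}

\subsection{Spanning disks}

\begin{Prop}\label{prop:disks}
The homotopy fiber of $\cL_{t,r}\to\cK$ is equivalent to $\cF_{p,q}$.
\end{Prop}

\begin{proof}
Write the disk as $D=P\cup C_n$, with the collar \eqref{eq:collar}, and let $b\in\p D$ be the point $\theta=\rho=0$. Let $\cD$ be the space of embeddings $j:D\to M$ such that $j|_{\p D}\in\cK$ and $dj$ maps $T_bD$ onto $\xi_{x_0}$, preserving orientation. Shrinking $D$ toward $b$ shows that $\cD$ is contractible. By isotopy extension, the restriction map $\cD\to\cK$ is a surjective Serre fibration. So the homotopy fiber in question is the preimage $\cD_\cL$ of $\cL_{t,r}$.

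\smallskip
\emph{Standardizing the collar.} Let $\cD_0\subset\cD_\cL$ consist of the disks which induce a positive multiple of $\beta_n$ on $C_n$. We claim that this inclusion is an equivalence. Restriction of disks to $C_n$ is a fibration, so it suffices to compare the two corresponding spaces of collars.

The space of all collars, with twisting $t$ and with the condition at $b$, is equivalent to $\cL_{t,r}$. This is because the framings of a knot with given twisting, fixed at one point, form a contractible space. Next, the form $\beta_n/2n$ is induced from $(J^1S^1,dz-y\,d\theta)$ by the embedding
$$y=\rho\cos n\theta,\qquad z=\frac{\rho\sin n\theta}{2n},$$
and $\xi$ twists $-n$ times relative to this collar. Rescaling $\rho$ preserves the foliation. So by Theorem~\ref{thm:known}(a), the space of standard collars is equivalent to the space of germs of contact embeddings of $J^1S^1$ along the zero section, with core in $\cL_{t,r}$. This is equivalent to $\cL_{t,r}$ by the parametric Legendrian neighborhood theorem. The claim follows.

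\smallskip
\emph{Passing to the foliation.} Fix a contact form $\alpha$ for $\xi$. Let $\widetilde\cD_0$ be the space of pairs $(j,u)$, where $j\in\cD_0$, $u$ is a positive function on $D$, and $u\,j^*\alpha=\beta_n$ on $C_n$. The choice of $u$ is convex, so $\widetilde\cD_0$ is equivalent to $\cD_0$. For the form $u\,j^*\alpha$ the disk $D$ is a tight completion of $P$. The rotation number of its boundary is $d_+(P)-d_-(P)$, by the usual count of singularities. So we get a map
$$\widetilde\cD_0\to\cF^\eta_{p,q},\qquad (j,u)\mapsto u\,j^*\alpha|_P,$$
where $\eta$ is the jet of $\beta_n$. It is onto, by Lemma~\ref{lem:completion} and Darboux's theorem. It is a microfibration: a small change of the form on $P$ extends to a small change of $\alpha$ supported near $j(P)$, and Gray's theorem turns the latter into an isotopy of $j$.

By Lemmas~\ref{lem:weiss} and \ref{lem:jet}, it remains to show that the fibers are contractible. Let $j_\lambda$ be a compact family in a fiber. By Theorem~\ref{thm:known}(a) we can write $j_\lambda=\phi_\lambda\circ j_0$, where the $\phi_\lambda$ are contact embeddings of an open ball $U\supset j_0(D)$ which fix $x_0$ and the ray of $v$. By Theorem~\ref{thm:known}(b) we identify $(U,x_0)$ with the standard $(\R^3,0)$. Precompose the $\phi_\lambda$ with dilations $\delta_s$, until they send a large ball containing $j_0(D)$ into $U$. Then conjugate them by $\delta_s$ and let $s\to0$. They converge to maps
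$$(w,z)\mapsto(Lw,\ \det L\cdot z),\qquad w\in\R^2,$$
where $L\in GL^+_2(\R)$ preserves the ray of $v$. These maps form a contractible group. Composing the whole deformation with $j_0$ contracts the family $j_\lambda$ in the fiber.
\end{proof}

\subsection{Colored systems}

A \emph{colored system} $\cW$ is a finite family of disjoint polygons in $\Int P$, in which every polygon of positive weight is colored red or blue. We require the red weights to add up to $p$ and the blue weights to $q$. Polygons of weight zero have no color. We write $\cW<\cW'$ if $\cW\ne\cW'$, every polygon of $\cW$ lies in the interior of a polygon of $\cW'$, and every colored polygon lies in one of the same color. Let $\fB$ be the resulting partially ordered set, with no topology.

Let $U_\cW\subset\cF_{p,q}$ be the open set of forms for which $\cW$ is a system of taut boxes, with $d_+=0$ on the boxes which are not red and $d_-=0$ on those which are not blue.

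Let $\sigma\subset\fB$ be a finite chain with least element $\cW_0$. Let $Z_\sigma$ be the space of nowhere vanishing 1-forms on the complement in $P$ of the interiors of the polygons of $\cW_0$, subject to one condition: along the sides of $P$, and of all polygons occurring in $\sigma$, the flow is transverse in the direction given by the labels. For $\tau\subset\sigma$, restriction gives a map $Z_\sigma\to Z_\tau$.

\begin{Prop}\label{prop:forms}
$\cF_{p,q}$ is equivalent to $\hocolim_\sigma Z_\sigma$.
\end{Prop}

\begin{proof}
Let $\beta\in\cF_{p,q}$ have finite type. We first show that $\fB(\beta)=\{\cW:\beta\in U_\cW\}$ is contractible. It contains the standard system $\cW^*$. Let $\cW_1,\dots,\cW_s$ be any finite subset. Using Proposition~\ref{prop:meet}, and working downward from the maximal elements, choose systems $\cW'_i$ of taut boxes with $\Inv\cW'_i=A\cap\Inv\cW_i$. We take $\cW_i'$ so small that it lies in the interior of $\cW_i$, of $\cW^*$, and of every $\cW'_j$ with $\cW_i<\cW_j$.

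Taut boxes have $d_\pm\le0$. So if a box has $d_-=0$, then so does every box of a taut system inside it, and similarly for $d_+$. Hence the $\cW'_i$ belong to $\fB(\beta)$, and all these inclusions respect the colors. The map $\cW_i\mapsto\cW'_i$ preserves order, and
$$\cW_i>\cW'_i<\cW^* .$$
Therefore the inclusion of our finite subset in $\fB(\beta)$ is null-homotopic. So $\fB(\beta)$ is contractible.

Lemma~\ref{lem:cover}, applied to $\cF^\circ_{p,q}$, and Section~\ref{sec:sing} now give
$$\cF_{p,q}\simeq\cF^\circ_{p,q}\simeq\hocolim_\sigma U^\circ_\sigma\simeq\hocolim_\sigma U_\sigma .$$

The restriction map $U_\sigma\to Z_\sigma$ is a microfibration, and is natural in $\sigma$. Take a form in $Z_\sigma$, and fill each polygon of $\cW_0$ with any taut form which has the right boundary jet and the right values of $d_\pm$. By Lemma~\ref{lem:glue}, $P$ and all the other polygons of $\sigma$ are then taut. They have the right values of $d_\pm$, by the definition of $\fB$ and of its order. So the fiber is a product of spaces $\cF^\eta_{w,0}$ and $\cF^\eta_{0,w}$, one for each polygon of $\cW_0$, where $w$ is its weight. By Proposition~\ref{prop:red} and Lemma~\ref{lem:weiss}, $U_\sigma\to Z_\sigma$ is an equivalence.
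\end{proof}

\subsection{Coprime polynomials}

Place $P$ in $\C$. Let $R_{p,q}$ be the space of pairs $(f,g)$ of coprime monic polynomials, of degrees $p$ and $q$, with all roots in $\Int P$.

\begin{Prop}\label{prop:poly}
$R_{p,q}$ is equivalent to $\hocolim_\sigma Z_\sigma$.
\end{Prop}

\begin{proof}
Let $Y$ be the space of triples $(f,g,h)$, where $(f,g)\in R_{p,q}$, the function $h:P\to\C^*$ is smooth, and $P$ is a box for the vector field
$$X=h\,\bar f\,\bar g .$$
A root of multiplicity $m$ is a zero of $X$ of index $-m$. The last condition confines the argument of $h$, at each point of $\p P$, to an interval of length at most $\pi$. These intervals have total winding zero, since $P$ has weight $p+q$. So for fixed $(f,g)$ the function $\log h$ ranges over a nonempty convex set, up to adding multiples of $2\pi i$. By Lemma~\ref{lem:weiss}, $Y\to R_{p,q}$ is an equivalence.

Let $V_\cW\subset Y$ be the open set where the polygons of $\cW$ are boxes for $X$, the roots of $f$ lie in the red ones, and the roots of $g$ lie in the blue ones. Near a root $z_0$ of multiplicity $m$, the leading term of $X$ is a constant multiple of $(\bar z-\bar z_0)^m$. So the root lies in arbitrarily small boxes of weight $m$. It follows that, for each point of $Y$, the set of those $\cW$ for which $V_\cW$ contains this point is nonempty, and any finite subset of it has a lower bound. Such a partially ordered set is contractible. By Lemma~\ref{lem:cover}, $Y\simeq\hocolim_\sigma V_\sigma$.

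Restricting the form $i_X\omega$ gives natural maps $V_\sigma\to Z_\sigma$. They are microfibrations, since a change of $X$ outside $\cW_0$ can be absorbed into $h$. A point of a fiber consists of the following data for each polygon of $\cW_0$, of weight $w$ say. The first is an unordered $w$-tuple of points in its interior, which are roots of $f$ or of $g$ according to the color. Such tuples form a space homeomorphic to $\C^w$. The second is an extension of $h$ over the polygon. Since $h$ has winding number zero along its boundary, the extensions of $\log h$ form a nonempty affine space. So the fibers are contractible, and Lemma~\ref{lem:weiss} finishes the proof.
\end{proof}

\subsection{Proof of Main Theorem}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:disks}, \ref{prop:forms} and \ref{prop:poly}, the homotopy fiber of $\cL_{t,r}\to\cK$ is equivalent to $R_{p,q}$. A homeomorphism $\Int P\cong\C$ identifies $R_{p,q}$ with the space of all pairs of coprime monic polynomials of degrees $p$ and $q$. By symmetry we may assume $k=p\le q$. Divide with remainder: $g=af+g_0$, where $a$ is monic of degree $q-p$ and $\deg g_0<p$. Then $(f,g)\mapsto(g_0/f,\,a)$ is a homeomorphism onto $\Rat_k\times\C^{q-p}$.
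\end{proof}

\section{Legendrian unknots in the standard 3-sphere}\label{sec:sphere}

From now on $M=S^3$ with its standard contact structure.

\subsection{The homotopy type}

\begin{Thm}\label{thm:sphere}
The space $\cL_{t,r}$ is equivalent to $\Rat_k$. The space of all Legendrian embeddings $S^1\to S^3$ which are topologically trivial and have invariants $(t,r)$ is equivalent to $U(2)\times\Rat_k$.
\end{Thm}

\begin{proof}
By Hatcher's theorem \cite{Ha}, $\cK$ is contractible. So the first statement follows from Theorem~\ref{thm:main}. The group $U(2)$ acts by contactomorphisms, simply transitively on the rays in the contact planes. Hence the second space is homeomorphic to $U(2)\times\cL_{t,r}$.
\end{proof}

G.~Segal \cite{Se} proved that the inclusion of $\Rat_k$ into the corresponding component of $\Omega^2S^2$ is an isomorphism on $\pi_j$ for $j<k$. F.~Cohen, R.~Cohen, B.~Mann and R.~J.~Milgram \cite{CCMM} proved that $\Rat_k$ has the homology of the braid group on $2k$ strands. This gives the following.

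\begin{Cor}\label{cor:groups}
Let $k\ge1$. Then $\pi_1(\cL_{t,r})\cong\Z$, and $\pi_j(\cL_{t,r})\cong\pi_{j+2}(S^2)$ for $1\le j<k$. The homology of $\cL_{t,r}$ is that of the braid group on $2k$ strands. For $k=1$ the space $\cL_{t,r}$ is equivalent to a circle.
\end{Cor}

\subsection{Genuine vs. formal families}

A \emph{formal Legendrian embedding} is a smooth embedding $\gamma:S^1\to S^3$ together with a homotopy, through nonvanishing vector fields along $\gamma$, from $\gamma'$ to a field tangent to $\xi$. Fern\'andez and Min \cite[Question 1.1]{FM} asked whether, in a contact 3-manifold, a sphere of Legendrian embeddings of positive dimension can be contractible formally without being contractible. It can.

\begin{Thm}\label{thm:rigid}
Suppose that $k=2$, for instance $(t,r)=(-5,0)$. Then there is a 2-sphere of Legendrian unknots in $S^3$ with these invariants which has infinite order in $\pi_2$ of the space of Legendrian embeddings, and which is null-homotopic in the space of formal Legendrian embeddings.
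\end{Thm}

\begin{proof}
We first recall why $\pi_2(\Rat_2)\cong\Z$. Up to translation, an element of $\Rat_2$ is $(az+b)/(z^2+c)$ with $b^2+a^2c\ne0$. The map $b^2+a^2c$ to $\C^*$ is a fiber bundle, since it is homogeneous in $(a,b)$. Its fiber $\{b^2+a^2c=1\}$ is covered by the complements of the two lines $\{a=0,\ b=\mp1\}$. Each complement is a copy of $\C^2$, with coordinates $a$ and $(b\mp1)/a^2$, and they meet in $\C^*\times\C$. So the fiber is equivalent to $S^2$, and $\pi_2(\Rat_2)\cong\Z$.

Now consider the formal Legendrian embeddings with $\gamma\in\cK$, whose homotopy stays in the ray of $v$ at the base point. Trivialize $TS^3$ compatibly with $\xi$. This space fibers over the contractible space $\cK$, and its fiber is the homotopy fiber of $\Omega S^1\to\Omega S^2$. Each of its components is therefore equivalent to a component of $\Omega^2S^2$, and has $\pi_2\cong\pi_4(S^2)\cong\Z/2$.

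So twice a generator of $\pi_2(\cL_{t,r})\cong\Z$ is formally null-homotopic. By the product decomposition in the proof of Theorem~\ref{thm:sphere}, it still has infinite order when the base point is released.
\end{proof}

By Corollary~\ref{cor:groups} we have $\pi_2(\cL_{-7,0})\cong\Z/2$. Hence the sphere just constructed for $(t,r)=(-5,0)$ becomes contractible after one more pair of opposite stabilizations at the base point.

\begin{thebibliography}{CCMM}

\bibitem[CP]{CP} R.~Casals and \'A.~del Pino, Classification of Engel knots, arXiv:1710.11034.

\bibitem[CCMM]{CCMM} F.~R.~Cohen, R.~L.~Cohen, B.~M.~Mann and R.~J.~Milgram, The topology of rational functions and divisors of surfaces, \emph{Acta Math.} 166 (1991), 163--221.

\bibitem[Co]{Co} C.~Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, AMS, 1978.

\bibitem[CE]{CE} C.~Conley and R.~Easton, Isolated invariant sets and isolating blocks, \emph{Trans. Amer. Math. Soc.} 158 (1971), 35--61.

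\bibitem[DLA]{DLA} F.~Dumortier, J.~Llibre and J.~C.~Art\'es, \emph{Qualitative theory of planar differential systems}, Springer, 2006.

\bibitem[E1]{E1} Y.~Eliashberg, Classification of contact structures on $\R^3$, \emph{Internat. Math. Res. Notices} (1993), no.~3, 87--91.

\bibitem[E2]{E2} Y.~Eliashberg, Legendrian and transversal knots in tight contact 3-manifolds, in \emph{Topological methods in modern mathematics}, Publish or Perish, 1993, 171--193.

\bibitem[EF]{EF} Y.~Eliashberg and M.~Fraser, Topologically trivial Legendrian knots, \emph{J. Symplectic Geom.} 7 (2009), 77--127.

\bibitem[EM]{EM} Y.~Eliashberg and N.~Mishachev, The space of tight contact structures on $\R^3$ is contractible, arXiv:2108.09452.

\bibitem[FFPS]{FFPS} D.~Farias, E.~Fern\'andez, F.~Presas and G.~S\'anchez-Arellano, Convex disks with Legendrian boundary in overtwisted contact 3-manifolds, arXiv:2501.09232.

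\bibitem[FMP]{FMP} E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas, Spaces of tight contact structures in dimension 3, arXiv:2012.14948.

\bibitem[FM]{FM} E.~Fern\'andez and H.~Min, Spaces of Legendrian cables and Seifert fibered links, arXiv:2310.12385.

\bibitem[Ge]{Ge} H.~Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Gi]{Gi} E.~Giroux, Convexit\'e en topologie de contact, \emph{Comment. Math. Helv.} 66 (1991), 637--677.

\bibitem[Ha]{Ha} A.~Hatcher, A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$, \emph{Ann. of Math.} 117 (1983), 553--607.

\bibitem[Lu]{Lu} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[Mu]{Mu} E.~Murphy, Loose Legendrian embeddings in high dimensional contact manifolds, arXiv:1201.2245.

\bibitem[Se]{Se} G.~Segal, The topology of spaces of rational functions, \emph{Acta Math.} 143 (1979), 39--72.

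\bibitem[We]{We} M.~Weiss, What does the classifying space of a category classify?, \emph{Homology Homotopy Appl.} 7 (2005), 185--195.

\bibitem[WY]{WY} F.~W.~Wilson and J.~A.~Yorke, Lyapunov functions and isolating blocks, \emph{J. Differential Equations} 13 (1973), 106--123.

\end{thebibliography}
\end{document}
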